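# A Toda theorem for the theory of the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entire real polynomial hierarchy lies in the third level of the counting hierarchy. For every fixed $k$, sentences over $\mathbb R$ with $k$ quantifier blocks can be decided in $\mathsf{BPP}^{\mathsf{PP}^{\mathsf{PP}}}$. The best previous bound was level $9k+17$, and level four for $k=1$. The proof also settles a conjecture of Schaefer and Štefankovič on compact quantifier domains. It extends to synthesis and robustness problems for cost quantiles in Markov chains.

## 1. Introduction

Haase, Kiefer and Lohrey [HKL] showed that cost quantiles in Markov chains, previously known to be computable in PSPACE, can be computed in the counting hierarchy
$$\mathsf C_0\mathsf P=\mathsf P,\qquad \mathsf C_{j+1}\mathsf P=\mathsf{PP}^{\mathsf C_j\mathsf P},\qquad \mathsf{CH}=\bigcup_j\mathsf C_j\mathsf P .$$

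The underlying question is whether exact numerical problems need polynomial space or only counting. It arises throughout probabilistic verification. Once probabilities are unknown, or are chosen by a controller or an adversary, the standard upper bounds come from the first-order theory of the reals. For instance, parameter synthesis for Markov chains is complete for the existential fragment [JKPW], and robustness requirements add quantifier alternations.

Let $\Sigma_k\mathbb R$ be the class of languages that reduce in polynomial time to the truth of sentences
$$\exists x_1\in\mathbb R^{n_1}\ \forall x_2\in\mathbb R^{n_2}\cdots Q_kx_k\in\mathbb R^{n_k}:\ \chi(x_1,\dots,x_k).$$
Here $\chi$ is a Boolean combination of integer polynomial inequalities, and the $n_j$ are part of the input. Write $\exists\mathbb R=\Sigma_1\mathbb R$ and $\mathbb R\mathsf{PH}=\bigcup_k\Sigma_k\mathbb R$.

### Previous results

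- Canny [Can] and Renegar [Ren] proved that $\exists\mathbb R$ and $\mathbb R\mathsf{PH}$, respectively, lie in PSPACE.
- Allender, Bürgisser, Kjeldgaard-Pedersen and Miltersen [ABKM] placed PosSLP in CH. Andrews, Garg and Schost [AGS] did the same for polynomial feasibility over $\mathbb C$.
- A recent preprint of OpenAI [OAI] proves $\exists\mathbb R\subseteq\mathsf C_{26}\mathsf P$ and $\Sigma_2\mathbb R\subseteq\mathsf{CH}$.
- The strongest bounds we know are in a preprint of Meiburg [Mei]:
$$\exists\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P,\qquad \Sigma_k\mathbb R\subseteq\mathsf C_{9k+17}\mathsf P .$$
It obtains $\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for the special case of semidefinite feasibility.

In these bounds each real quantifier block costs further levels of counting. For Boolean quantifiers, Toda's theorem $\mathsf{PH}\subseteq\mathsf P^{\mathsf{PP}}$ [Tod] shows that a fixed amount of counting suffices. Basu and Zell [BZ] proved an analogue for real machines and compact sentences, but their oracle computes Betti numbers and is not a Boolean counting oracle.

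### New results

**Theorem 1.** $\mathbb R\mathsf{PH}\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$. This holds even if the polynomials are given by arithmetic circuits.

The level is independent of $k$, and it improves the known bound already for $\exists\mathbb R$. In particular, $\mathbb R\mathsf{PH}$ is strictly contained in CH unless CH collapses to its third level.

**Theorem 2.** For every $k\ge1$, deciding $\Sigma_k$-sentences remains $\Sigma_k\mathbb R$-complete when all variables range over $[-1,1]$ and $\chi$ is a negation-free combination of strict inequalities.

Schaefer and Štefankovič conjecture this in the revised version of [SŠ], where it is recorded as known for $k\le2$.

**Theorem 3.** Fix $k$. Consider sentences with $k$ real quantifier blocks that may also contain terms $\Pr_x(K\le b)$. Here $K$ is the total cost in a cost chain, $x$ is a tuple of quantified transition probabilities, and $b$ is written in binary. Such sentences can be decided in $\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P$.

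Section 8 gives the precise model for Theorem 3.

### Method and credit

The proof has three new ingredients.

1. We turn a sentence into a min–max game on cubes, and show that the value of such a game is a critical value of one small circuit. All quantifier blocks can then be restricted to the real solutions of a single finite polynomial system. This reduction uses no counting (Sections 3 and 4).
2. A complex solution is real exactly when its ranks in two mirror-image orders agree (Section 7).
3. The joint distribution of ranks and signs can be approximated over one common denominator, using only two nested exponential sums (Section 6). The counting in Toda's theorem merges into the outer sum.

Perturbation to a finite system is the classical critical point method [BPR]. Computing norms from residues and formal exponentials is also central to [Mei, OAI]. Rank labels for real roots, and randomized recovery of a sign from residues, appear in [Mei]. The latter builds on [ABKM]. We prove the versions we need and use no result of [Mei] or [OAI].

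## 2. Conventions

The number $k$ is fixed. "Bounded" means bounded in terms of $k$, and polynomial bounds may depend on $k$. All constructions take polynomial time unless an oracle is mentioned.

An integer is *short* if it has polynomially many bits. A *circuit* is a polynomial-size arithmetic circuit over $+,-,\times$ and the constant $1$. For a circuit $f$ one can compute a short $M$ with $\deg f\le M$ and $\|f\|\le2^M$, where $\|f\|$ is the sum of the absolute values of the coefficients.

Circuits are closed under substitution, partial derivatives, powers with short exponents, and determinants [Ber]. In particular, $2^M$ is a circuit when $M$ is short.

A formula over $\mathbb R$ is *tame* if it has polynomial size, its atoms compare circuits, and it has a prenex form with a bounded number of quantifier blocks. A function is tame if its graph is. We write $\forall^\infty A$ for "for all sufficiently large real $A$". This quantifier preserves tameness.

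We use the degree and height bounds of quantifier elimination ([Ren]; [BPR, Theorem 14.16]) in the following form.

> From a tame formula one can compute a short even $M$ such that the formula is equivalent to a quantifier-free formula whose polynomials have degree less than $M$ and integer coefficients of absolute value less than $2^{M-1}$.

The quantifier-free formula itself is never computed.

**Lemma 4.** Let $\Theta$ be tame and let $M$ be as above.

(a) For every real tuple $w$, we have $\forall^\infty A\,\forall^\infty B\ \Theta(w,A,B)$ if and only if $\forall^\infty A\ \Theta(w,A,A^M)$.

(b) If $A$ is the only free variable, then $\forall^\infty A\ \Theta(A)$ if and only if $\Theta(2^M)$.

*Proof.* (a) Fix $w$ and consider a polynomial of the quantifier-free formula that is not identically zero in $(A,B)$. Its eventual sign is the sign of its leading coefficient, where monomials are ordered first by degree in $B$ and then by degree in $A$. Since all degrees are less than $M$, the same monomial leads after substituting $B=A^M$.

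(b) By Cauchy's bound, no nonzero polynomial of the formula has a root in $[2^M,\infty)$. ∎

## 3. From formulas to games

A *game* with parameters $w$ is a function
$$g(w)=\operatorname*{opt}_{x_1\in[-1,1]^{n_1}}\cdots\operatorname*{opt}_{x_r\in[-1,1]^{n_r}}f(w,x_1,\dots,x_r).$$
The number $r$ of rounds is bounded, each opt is max or min, and the payoff $f$ is a circuit. A game is continuous and tame.

We also allow the ranges $[-A,A]$, $[A,B]$ and $[0,B^2]$, through the substitutions $Ax$, $A+(B-A)x^2$ and $(Bx)^2$. Additive terms and nonnegative factors can be moved into the payoff. Negation exchanges max and min.

**Lemma 5.** From a tame prenex formula $\varphi(w)$ with $r\ge1$ alternating blocks, one can construct an $r$-round game $g(R,w)$ such that for every $w$
$$\varphi(w)\iff\forall^\infty R:\ g(R,w)\ge0 .$$
Existential blocks correspond to max and universal blocks to min.

*Proof.* We induct on the blocks, writing $\forall$ as $\neg\exists\neg$.

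*One existential block.* Remove negations. Using fresh variables, replace $f\ge0$ by $f-z^2=0$ and $f>0$ by $fz^2-1=0$. Replace conjunctions by sums of squares and disjunctions by products. The formula becomes $\exists y\,F(w,y)=0$. Take $g(R,w)=\max_x\,(-F(w,Rx)^2)$.

*Negation.* Suppose $g$ represents $\varphi$. For fixed $w$, the set $\{R:g(R,w)\ge0\}$ is semialgebraic. Hence
$$\neg\varphi(w)\iff\forall^\infty A:\ g(A,w)<0\iff\forall^\infty A\,\forall^\infty B:\ -Bg(A,w)-1\ge0 .$$
By Lemma 4(a), the game $-A^Mg(A,w)-1$ represents $\neg\varphi$.

*A further existential block.* Suppose $g$ represents $\psi(w,y)$, and $\psi$ begins with $\forall$. Then
$$\exists y\,\psi(w,y)\iff\forall^\infty A\ \exists y\in[-A,A]^m\ \forall R\ge A:\ g(R,w,y)\ge0 .$$
For fixed $A$, consider the set of $y\in[-A,A]^m$ with $g(R,w,y)\ge0$ for all $R\in[A,B]$. These sets are compact and decrease with $B$. Their intersection is nonempty exactly when each of them is. So the condition is equivalent to
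$$\forall^\infty A\,\forall^\infty B:\quad \max_{y\in[-A,A]^m}\ \min_{R\in[A,B]}\ g(R,w,y)\ge0 .$$
Substitute $B=A^M$ by Lemma 4(a). The minimum over $R$ merges with the first round of $g$, which is a minimum. ∎

**Corollary 6.** From a sentence with $k$ alternating blocks one can construct a parameter-free $k$-round game, with the same alternation pattern, whose value is at least $1$ if the sentence is true and at most $-1$ otherwise.

*Proof.* Lemmas 5 and 4(b) give a game whose value $g_0$ is nonnegative exactly when the sentence is true. We have $\forall^\infty A:\ |Ag_0+1|\ge1$. By Lemma 4(b), the game $2^Mg_0+1$ has the required gap for a suitable short $M$. ∎

**Proof of Theorem 2.** Membership is clear. For hardness, take the game of Corollary 6, with payoff $f(x)$. Choose a polynomially bounded $b$ such that every gate of $f$ has absolute value at most $2^{2^b}$ on the cube.

Add to the last block a tuple $z$ of variables in $[-1,1]$. It consists of $\epsilon_0,\dots,\epsilon_b$ and one variable $z_\gamma$ for each gate $\gamma$. Consider the equations $2\epsilon_0=1$ and $\epsilon_{i+1}=\epsilon_i^2$, together with one equation per gate, according to its type:
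$$z_\gamma=\epsilon_b,\qquad z_\gamma=\epsilon_bx_i,\qquad z_\gamma=z_{\gamma'}\pm z_{\gamma''},\qquad \epsilon_bz_\gamma=z_{\gamma'}z_{\gamma''}.$$
Let $F(x,z)$ be the sum of the squared residuals. For each $x$ in the cube, $F(x,\cdot)$ has exactly one zero. This zero lies in the cube and has $z_{\rm out}=2^{-2^b}f(x)$.

If the last block is universal, take $\chi$ to be $F>0\ \vee\ z_{\rm out}>0$. This holds for all $z$ exactly when $f(x)>0$.

Suppose the last block is existential. The function $F$ is positive on the compact subset of the cube where $f(x)\le-1$ and $z_{\rm out}\ge0$. By Lemma 4(b), it is at least $2^{-2^c}$ there, for a polynomially bounded $c$. Add variables $\eta_0,\dots,\eta_c$ to the last block and take $\chi$ to be
$$z_{\rm out}>0\ \wedge\ F<\eta_c\ \wedge\ 0<2\eta_0<1\ \wedge\ \bigwedge_{i<c}0<\eta_{i+1}<\eta_i^2 .$$
This is satisfiable when $f(x)\ge1$ and unsatisfiable when $f(x)\le-1$. By the gap in Corollary 6, the new sentence is equivalent to the original one. ∎

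Games also approximate every tame function, including discontinuous ones.

**Lemma 7.** From a tame function $\theta:\mathbb R^m\to\mathbb R$ one can construct a game $h(A,B,w)$ such that, for every $w$ and every $\delta>0$,
$$\forall^\infty A\,\forall^\infty B:\quad |h(A,B,w)-\theta(w)|\le\delta .$$

*Proof.* Let $g(R,w,t)$ represent the formula $t=\theta(w)$ as in Lemma 5. Put
$$\psi_B(t)=\min_{R\in[A,B],\ \lambda\in[0,B^2]}\bigl(t+\lambda g(R,w,t)\bigr),\qquad h=\max_{|t|\le A}\psi_B(t).$$
Fix $w$ and write $\theta=\theta(w)$. Take $A\ge|\theta|$ so large that $g(R,w,\theta)\ge0$ for all $R\ge A$. For $B\ge A$ we then have $\psi_B(\theta)=\theta$, so $h\ge\theta$.

For $t\ne\theta$, some $R\ge A$ has $g(R,w,t)<0$, so $\psi_B(t)$ decreases to $-\infty$. Thus the open sets $\{t:\psi_B(t)<\theta\}$ increase with $B$ and cover the compact set $[\theta+\delta,A]$. One of them contains it. Since $\psi_B(t)\le t$ always holds, we get $h\le\theta+\delta$ for all large $B$. ∎

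## 4. One finite system for all quantifier blocks

A *trigonometric circuit* in angles $\beta$ is a circuit in the quantities $\cos\beta_i$ and $\sin\beta_i$, and possibly in ordinary parameters.

**Lemma 8.** From a game $g(w)$ one can construct a trigonometric circuit $\Phi(w,\beta)$ such that, for every $w$, the number $g(w)$ is a critical value of $\Phi(w,\cdot)$.

*Proof.* We use two standard facts about the Clarke gradient $\partial u$ of a Lipschitz function $u$ on $\mathbb R^N$ [Cla, Chapter 2].

- The set $\partial u(\alpha)$ is the convex hull of the limits of gradients $\nabla u(\alpha_i)$, taken at points of differentiability $\alpha_i\to\alpha$.
- If $u(\alpha+a)\le u(\alpha)+\langle\xi,a\rangle+o(|a|)$, or if the same holds with $\ge$, then $\xi\in\partial u(\alpha)$.

The construction will not depend on $w$, which we suppress. Write every coordinate of every move as the cosine of an angle. Let $g_j(\alpha)$ be the value of the game after the first $j$ moves have been fixed by the angles $\alpha$. Each $g_j$ is Lipschitz.

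By downward induction we construct trigonometric circuits $\Phi_j(\alpha,\beta)$ with this property:

> For every $\alpha$ and every $\xi\in\partial g_j(\alpha)$, there is $\beta$ with $\Phi_j=g_j(\alpha)$, $\ \nabla_\alpha\Phi_j=\xi$ and $\nabla_\beta\Phi_j=0$.

For $j=r$, take the payoff. The case $j=0$ is the lemma.

Suppose $\Phi_j$ is given, and $g_{j-1}(\alpha)=\operatorname{opt}_\gamma g_j(\alpha,\gamma)$ with $\alpha\in\mathbb R^N$. Let $J(\alpha)$ be the set of $\xi$ for which some $(\gamma,\beta)$ satisfies
$$\Phi_j(\alpha,\gamma,\beta)=g_{j-1}(\alpha),\qquad\nabla_\alpha\Phi_j=\xi,\qquad\nabla_{\gamma,\beta}\Phi_j=0 .$$
The graph of $J$ is closed, because $(\gamma,\beta)$ ranges over a compact torus.

Suppose $g_{j-1}$ is differentiable at $\alpha$ with gradient $\xi$, and let $\gamma$ be an optimal move. If opt is max, then for all $a$ and $c$
$$g_j(\alpha+a,\gamma+c)\le g_{j-1}(\alpha+a)=g_j(\alpha,\gamma)+\langle\xi,a\rangle+o(|a|).$$
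If opt is min, the inequality is reversed. In both cases $(\xi,0)\in\partial g_j(\alpha,\gamma)$, so $\xi\in J(\alpha)$ by induction. Taking limits and convex hulls gives
$$\partial g_{j-1}(\alpha)\subseteq\operatorname{conv}J(\alpha)\qquad\text{for every }\alpha .$$

Let $\lambda_0(\tau),\dots,\lambda_N(\tau)$ be the squared coordinates of the usual angular parametrization of the unit sphere $S^N$. They sum to $1$ and range over the whole simplex. Define
$$\Phi_{j-1}=\sum_{l=0}^N\lambda_l(\tau)\,\Phi_j(\alpha,\gamma_l,\beta_l),$$
with auxiliary angles $\tau$, $\gamma_l$ and $\beta_l$.

Given $\xi\in\partial g_{j-1}(\alpha)$, Carathéodory's theorem gives $\xi=\sum_l\lambda_l(\tau)\xi_l$ with $\xi_l\in J(\alpha)$. Choose witnesses $(\gamma_l,\beta_l)$ for the $\xi_l$. At this point $\Phi_{j-1}=g_{j-1}(\alpha)$ and $\nabla_\alpha\Phi_{j-1}=\xi$. The derivatives in $\gamma_l$ and $\beta_l$ vanish. The gradient in $\tau$ is $g_{j-1}(\alpha)\,\nabla\sum_l\lambda_l=0$.

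Each of the boundedly many rounds multiplies the circuit size by a polynomial. ∎

A *monic system* in variables $y_1,\dots,y_m$ is a system
$$y_i^{d_i}=G_i(y)\qquad(1\le i\le m),$$
where each $d_i\ge1$ is short and each $G_i$ is a circuit of total degree less than $d_i$. It has finitely many complex solutions (see Section 5). The empty system has one solution.

**Lemma 9.** Let $\mathcal S$ be a monic system in variables $w$, let $\theta(w)$ be a tame real-valued function, and let $\delta=2^{-M}$ with $M$ short. One can extend $\mathcal S$ to a monic system $\mathcal S'$ in variables $(w,y)$, and construct a circuit $u$, with the following property. Every real solution $w$ of $\mathcal S$ extends to a real solution $(w,y)$ of $\mathcal S'$ with $|u(w,y)-\theta(w)|\le\delta$.

*Proof.* Take $h$ from Lemma 7 and apply Lemma 8 to it. Regard the result as an ordinary circuit $\Phi(A,B,w,y)$, where $y$ lists variables $c_i,s_i$ that stand for $\cos\beta_i,\sin\beta_i$. Put
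$$H=\sum_i(c_i^2+s_i^2-1)^2+\sum_i\Bigl(c_i\frac{\partial\Phi}{\partial s_i}-s_i\frac{\partial\Phi}{\partial c_i}\Bigr)^2 .$$
Choose a short $d>\deg H$. With a further parameter $E$, consider the equations
$$y_i^d=-E\,\frac{\partial H}{\partial y_i}.\tag{1}$$

Fix $A,B,w$ and let $v=h(A,B,w)$. The real zeros of $H$ are the critical points of $\Phi$ on the torus. The critical values form a semialgebraic set, which has measure zero by Sard's theorem and is therefore finite. Choose $0<\rho\le\delta/2$ such that $v\pm\rho$ are not critical values. Let
$$U=\{y:\ |y|_\infty\le2,\ |\Phi-v|\le\rho\},$$
and let $U^\circ$ be the open subset where both inequalities are strict.

The function $H$ is positive on the compact set $U\setminus U^\circ$. By Lemma 8, it vanishes at a point of $U^\circ$. So for all large $E$, the minimum of $EH+\sum_iy_i^{d+1}/(d+1)$ on $U$ is attained in $U^\circ$. The minimizer satisfies (1) and $|\Phi-v|\le\delta/2$.

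Let $\Theta(A,B,E)$ be the tame formula "for every real solution $w$ of $\mathcal S$, some real $y$ satisfies (1) and $|\Phi-\theta(w)|\le\delta$". There are finitely many such $w$. Lemma 7 and the preceding paragraph therefore give
$$\forall^\infty A\,\forall^\infty B\,\forall^\infty E:\ \Theta(A,B,E).$$
Apply Lemma 4(b) three times to fix $A$, then $B$, then $E$, as circuit constants for which $\Theta$ holds. Append (1) to $\mathcal S$ and set $u=\Phi$. ∎

The lemma applies to a vector-valued $\theta$ by using disjoint new variables for each coordinate.

**Proposition 10.** From a sentence with $k$ blocks one can construct a monic system, with a nonempty set $V_{\mathbb R}$ of real solutions, and an equivalent sentence
$$Q_1v_1\in V_{\mathbb R}\cdots Q_kv_k\in V_{\mathbb R}:\ \chi(v_1,\dots,v_k).\tag{2}$$
Here $\chi$ is a Boolean combination of conditions $f_l>0$, and the $f_l$ are circuits.

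*Proof.* Take the game of Corollary 6, with payoff $f$. Let $g_j(x_1,\dots,x_j)$ be its value after $j$ moves. Let $\theta_j(x_1,\dots,x_{j-1})$ be the lexicographically least optimal $j$-th move. This function is defined for all real arguments and is tame.

Let $L=2^M$, with $M$ short, be a Lipschitz constant for $f$ on the cube in the maximum norm. It is also one for every $g_j$. Choose $\delta=2^{-M'}\le1/(4kL)$, with $M'$ short.

Start with the empty system $\mathcal S_0$. For $j=1,\dots,k$, apply Lemma 9 to $\mathcal S_{j-1}$ and the function
$$w\mapsto(1-\delta)\,\theta_j\bigl(u_1(w),\dots,u_{j-1}(w)\bigr).$$
This gives an extension $\mathcal S_j$ and a vector $u_j$ of circuits. Every real solution of $\mathcal S_{j-1}$ has a real extension at which $u_j$ lies in the cube and is within $2\delta$ of an optimal move.

Define a finite game. A position after $j$ moves is a real solution of $\mathcal S_j$ at which $u_1,\dots,u_j$ lie in their cubes. A move extends the solution, and the payoff is $f(u_1,\dots,u_k)$.

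Every available move is legal in the original game, and some available move is within $2\delta$ of an optimal one. By backward induction, the value of a position differs from $g_j(u_1,\dots,u_j)$ by at most $2(k-j)L\delta\le1/2$. So the finite game has positive value exactly when the sentence is true.

Let $V_{\mathbb R}$ be the set of real solutions of $\mathcal S_k$. Every real solution of $\mathcal S_j$ extends to one of these. We may therefore describe the $j$-th move by a point $v_j\in V_{\mathbb R}$, subject to two conditions: $v_j$ agrees with $v_{j-1}$ on the variables of $\mathcal S_{j-1}$, and $u_j(v_j)$ lies in the cube. These conditions are quantifier-free, so positivity of the value has the form (2). ∎

## 5. Arithmetic tools

### Sums over solutions

The equations of a monic system form a monic Gröbner basis. So the quotient ring is a free $\mathbb Z$-module of rank $D=\prod_id_i$, which is short. Let $V$ be the list of the $D$ complex solutions with multiplicity. It is invariant under conjugation. **All sums, products and counts over $V$ include multiplicities.** Systems in disjoint variables combine to a system whose list is the product of the lists.

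For $F\in\mathbb Z[y]$, the values $F(v)$ are the eigenvalues of multiplication by $F$, which is an integer matrix. Hence they are algebraic integers. Their sum, their product, and the product of the nonzero ones are integers.

Considering a largest coordinate of $v$ shows that $|v|_\infty\le\max(1,\max_i\|G_i\|)$. So for a circuit $F$ we can compute a short $M$ such that, for all $v\in V$,
$$F(v)=0\quad\text{or}\quad2^{-M}\le|F(v)|\le2^M.\tag{3}$$
The lower bound follows from the upper bound, since the product of the nonzero values has modulus at least $1$.

For a prime $p$ and a univariate polynomial $F$, with $\deg F<p-1$ and $0\le b<p-1$, we have
$$[T^b]F\equiv-\sum_{a\in\mathbb F_p^*}a^{-b}F(a)\pmod p.\tag{4}$$

**Lemma 11.** Let a monic system and a short $e$ be given. For all primes $p$ above a short threshold, there are polynomial-time computable weights $\omega_p(a)$ such that
$$\sum_{v\in V}F(v)\equiv\sum_{a\in(\mathbb F_p^*)^m}\omega_p(a)F(a)\pmod p$$
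for every polynomial $F$ of degree less than $e$ with $p$-integral rational coefficients.

*Proof.* Let $J$ be the Jacobian determinant of the polynomials $y_i^{d_i}-G_i$. The trace–residue formula [SS, CDS] states that $\sum_vF(v)$ is the coefficient of $(y_1\cdots y_m)^{-1}$ in
$$FJ\prod_i\sum_{j\ge0}G_i^j\,y_i^{-d_i(j+1)} .$$
The $j$-th term of the $i$-th series has total degree at most $-d_i-j$, and $\deg J\le\sum_i(d_i-1)$. So only terms with $j<e$ contribute.

We may assume $e=2^b$. Then $\sum_vF(v)$ is the coefficient of $\prod_iy_i^{d_ie-1}$ in
$$F\cdot J\prod_i\prod_{l<b}\bigl(y_i^{d_i2^l}+G_i^{2^l}\bigr).$$
The factor multiplying $F$ is a circuit. Apply (4) in each variable. ∎

### Products and signs

**Lemma 12.** A product of exponentially many nonzero elements of $\mathbb F_p$, each computable in polynomial time from its index, is computable in $\mathsf{FP}^{\mathsf{PP}}$.

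*Proof.* With an NP oracle, factor $p-1$ and find a generator $\gamma$ of $\mathbb F_p^*$. The sum of the discrete logarithms of the factors is the number of triples $(i,e,e')$ such that $0\le e'<e<p-1$ and $\gamma^e$ is the $i$-th factor. This is a $\#\mathsf P$ function. Raise $\gamma$ to it. ∎

Call a family of integers $X_z$, indexed by strings, *summable* if there are a bound $M=2^{\mathrm{poly}(|z|)}$ and a function $g\in\#\mathsf P^{\mathsf{PP}}$ such that
$$|X_z|\le2^M\qquad\text{and}\qquad X_z\equiv g(z,p)\pmod p\quad\text{for all primes }p>M .$$
Equivalently, $X_z$ is congruent modulo $p$ to an exponential sum whose terms are computable in $\mathsf{FP}^{\mathsf{PP}}$.

Integers computable in polynomial time are summable. Summable families are closed under uniform exponential sums and under products of polynomially many factors, because $\#\mathsf P^{\mathsf{PP}}$ is. They are closed under negation, by multiplying $g$ by $p-1$.

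**Lemma 13.** The sign of a nonzero summable integer $X=X_z$ can be computed in randomized polynomial time with a $\mathsf C_2\mathsf P$ oracle, with exponentially small error probability.

*Proof.* For integers $l\ge M$, put $\Pi_l=\prod_{M<p\le l}p$ and $x_l=X/\Pi_l$. Then $|x_M|\ge1$. By Chebyshev's estimates there is a short $L$ with $|x_L|<1/8$.

Let $Y_l$ be an integer nearest to $x_l$. The nonzero $Y_l$ with $M\le l\le L$ have at most $LM$ prime divisors in total. Choose a random prime $r>L$ from a sufficiently long interval of short integers. Except with exponentially small probability, $r$ divides no nonzero $Y_l$. Assume this is the case.

For each prime $p\mid r\Pi_l$, let $c_p\in[0,p)$ be the inverse of $r\Pi_l/p$ modulo $p$. It is computable in $\mathsf{FP}^{\mathsf{PP}}$ by Lemma 12. Chinese remaindering gives
$$\frac{x_l}{r}\equiv\sum_{p\mid r\Pi_l}g(z,p)\,\frac{c_p}{p}\pmod1 .$$
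The sum $\sum_pg(z,p)\lfloor2^bc_p/p\rfloor$ is a $\#\mathsf P^{\mathsf{PP}}$ function, so a $\mathsf C_2\mathsf P$ oracle evaluates it. The number of terms and the values $g(z,p)$ are short. A polynomial $b$ therefore gives a number $\tilde x_l\in[-r/2,r/2)$ that is within $\epsilon=1/(100L)$ of $x_l$ in $\mathbb R/r\mathbb Z$.

Call $l$ *small* if $|\tilde x_l|<1/4$.

- If $l$ is small, then $r\mid Y_l$. Hence $Y_l=0$ and $|x_l-\tilde x_l|\le\epsilon$.
- If $l$ is not small, then $|x_l|\ge1/4-\epsilon>1/8$.

Thus $L$ is small and $M$ is not. Binary search finds a small $l$ such that $l-1$ is not small. Then $|x_l|\ge|x_{l-1}|/L>\epsilon$, so $X$ has the sign of $\tilde x_l$. ∎

### A half-plane test

The next lemma uses the scaled Newton iteration for the sign function. We write $\mathbf 1[\cdot]$ for an indicator.

**Lemma 14.** Given $b\ge1$ in unary, one can construct circuits $P,Q\in\mathbb Z[z]$ such that
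$$Q(z)\ne0\qquad\text{and}\qquad\bigl|P(z)/Q(z)-\mathbf 1[\operatorname{Re}z>0]\bigr|\le2^{-b}$$
for all complex $z$ with $1\le|z|\le2^{2^b}$ and $|\operatorname{Re}z|\ge2^{-b}|z|$.

*Proof.* Put $K=2^b$. We compose maps $z\mapsto(z+1/z)/(2L)$ with integers $L\ge1$. These maps are odd, so assume $\operatorname{Re}z>0$.

The cone $\{z\ne0:\operatorname{Re}z\ge|z|/K\}$ is closed under inversion and addition, so each map preserves it. On this cone, $|z+1/z|\ge(|z|+1/|z|)/K\ge2/K$. Hence the map sends moduli in $[1/(KL^2),KL^2]$ to moduli in $[1/(KL),KL]$.

Apply the maps with $L=2^{2^{b-1}},2^{2^{b-2}},\dots,2$. Afterwards $1/(2K)\le|z|\le2K$. For $\xi=(z-1)/(z+1)$ this gives
$$1-|\xi|^2=\frac{4\operatorname{Re}z}{|z+1|^2}\ge\frac1{2K^2}.$$
The map with $L=1$ squares $\xi$. After $3b+4$ such steps, $|\xi|\le e^{-4K}$ and hence $|z-1|\le1/K$. Output $(1+z)/2$.

To obtain $P$ and $Q$, carry numerators and denominators separately. No iterate is zero, so no denominator vanishes. ∎

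## 6. Histograms with a common denominator

Let $W$ and $V$ be the solution lists of two monic systems, and put $D=|V|$. Let $F_1,\dots,F_s$ be circuits in the variables of both systems. Suppose that a given short $K$ satisfies
$$|\operatorname{Re}F_l(w,v)|\ge|F_l(w,v)|/K\qquad\text{for all }l,\ w\in W,\ v\in V.\tag{5}$$
Define
$$c_l(w)=\#\{v\in V:\operatorname{Re}F_l(w,v)>0\},\qquad h(c)=\#\{w\in W:(c_1(w),\dots,c_s(w))=c\}.$$

**Proposition 15.** Given these data and $t$ in unary, there are summable integers $N\ne0$ and $S_c$, for $c\in\{0,\dots,D\}^s$, such that $|S_c/N-h(c)|\le2^{-t}$.

*Proof.* Put $b_l=(D+1)^{l-1}$, and identify $c$ with the short integer $\sum_lb_lc_l$.

**Construction.** By (3) and (5), there is $Z=2^M$, with $M$ short, such that $Z|\operatorname{Re}F_l|\ge1$ at every point of $W\times V$ where $F_l\ne0$. At every point of $W\times V$, the number $z=2ZF_l-1$ then satisfies
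$$|z|\ge1,\qquad|\operatorname{Re}z|\ge|z|/(3K),\qquad\operatorname{Re}z>0\iff\operatorname{Re}F_l>0 .$$
For any sufficiently large polynomial $b$, Lemma 14 gives circuits $P_l,Q_l$ such that, on $W\times V$, $Q_l$ does not vanish and $P_l/Q_l$ is within $\eta=2^{-b}$ of $\mathbf 1[\operatorname{Re}F_l>0]$.

With a new variable $T$, set
$$Q=\prod_lQ_l,\qquad U=\prod_l\bigl(Q_l+(T^{b_l}-1)P_l\bigr),$$
$$N=\prod_{w\in W}\prod_{v\in V}Q(w,v),\qquad S(T)=\sum_{w\in W}\ \prod_{v\in V}U(T,w,v)\prod_{w'\ne w}\prod_{v\in V}Q(w',v).$$
Here $w'\ne w$ omits one entry of the list $W$. Let $S_c=[T^c]S$. The number $N$ is a nonzero integer, and
$$\frac{S(T)}N=\sum_{w}\prod_{v}\prod_l\Bigl(1+(T^{b_l}-1)\frac{P_l(w,v)}{Q_l(w,v)}\Bigr).$$

With exact indicators in place of $P_l/Q_l$, the right side would be $\sum_ch(c)T^c$. Each factor differs from the corresponding monomial by at most $2\eta$ in the norm $\|\cdot\|$. So the error in each coefficient is at most $|W|\bigl((1+2\eta)^{sD}-1\bigr)$. This is at most $2^{-t}$ for a suitable polynomial $b$.

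**Summability.** Put $\Delta=|W|D$, $q=1-Q$ and $u=1-U$. With another variable $\sigma$, define $\hat S(\sigma,T)$ by replacing $Q$ with $1-\sigma q$, and $U$ with $1-\sigma u$, in the definition of $S$. Then $\deg_\sigma\hat S\le\Delta$ and $\hat S(1,T)=S(T)$.

Treating $w$ as a tuple of indeterminates, define
$$\Lambda(\sigma,T,w)=-\sum_{e=1}^{\Delta}\frac{\sigma^e}{e}\Biggl(\sum_{v\in V}\bigl(u(T,w,v)^e-q(w,v)^e\bigr)+\sum_{(w',v)\in W\times V}q(w',v)^e\Biggr).$$
The expression in large parentheses is a polynomial in $(T,w)$ with integer coefficients. At a point $w\in W$, the polynomial $\Lambda$ is the truncated logarithm of the corresponding summand of $\hat S$. Therefore
$$\hat S(\sigma,T)\equiv\sum_{w\in W}\sum_{j=0}^{\Delta}\frac{\Lambda(\sigma,T,w)^j}{j!}\pmod{\sigma^{\Delta+1}}.\tag{6}$$

So the $S_c$ are rational. They are also algebraic integers, and hence they are integers. By their definitions and the bound on the solutions, $|S_c|$ and $|N|$ are at most $2^{M'}$ for a short $M'$.

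All degrees on the right side of (6) are short, and all denominators are units modulo any prime $p>\Delta$. Apply (4) in $\sigma$ and in $T$, and apply Lemma 11 to $W$. For all primes above a short threshold,
$$S_c\equiv\sum_{e=0}^{\Delta}\ \sum_{j=0}^{\Delta}\ \sum_{\sigma,T\in\mathbb F_p^*}\ \sum_a\ \omega^W_p(a)\,\sigma^{-e}\,T^{-c}\,\frac{\Lambda(\sigma,T,a)^j}{j!}\pmod p.\tag{7}$$

By Lemma 11 for $V$ and for $W\times V$, the residue of $\Lambda(\sigma,T,a)$ is a single exponential sum of terms computable in polynomial time. It is therefore computable in $\mathsf{FP}^{\mathsf{PP}}$. So is $j!\bmod p$, by Lemma 12. Modular powers and inverses take polynomial time. Thus each term of (7) is computable in $\mathsf{FP}^{\mathsf{PP}}$, and $S_c$ is summable.

Finally, $U=Q$ at $T=1$, so $\sum_cS_c=|W|N$. Since $|W|$ is invertible modulo every prime $p>|W|$, the integer $N$ is summable too. ∎

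## 7. Proof of Theorem 1

By Proposition 10 it suffices to decide (2). Let $V\subset\mathbb C^m$ be the solution list of the system, let $D=|V|$, and let $f_1,\dots,f_q$ be the circuits in $\chi$.

### Step 1: two mirror-image orders

Choose $a_0,\dots,a_m,b_0,\dots,b_m$ independently and uniformly from $\{1,\dots,K_0\}$, where $K_0$ is a short power of two. Put
$$\ell_\pm(y)=\sum_{j=1}^m(a_j\pm ib_j)y_j .$$

Fix $0\ne y\in\mathbb C^m$ and a sign. Let $\mu$ be the largest of the numbers $|\operatorname{Re}y_j|$ and $|\operatorname{Im}y_j|$. Once the other coefficients are fixed, at most one value of the coefficient multiplying that entry gives $|\operatorname{Re}\ell_\pm(y)|<\mu/2$. Also $|\ell_\pm(y)|\le2mK_0\mu$. So with probability at least $1-1/K_0$,
$$\operatorname{Re}\ell_\pm(y)\ne0\qquad\text{and}\qquad|\operatorname{Re}\ell_\pm(y)|\ge|\ell_\pm(y)|/(4mK_0).$$
The same argument applies to $(a_0\pm ib_0)z$ for a fixed $0\ne z\in\mathbb C$.

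Take $K_0\ge20(D^2+qD^k)$. With probability at least $9/10$, these inequalities hold for both signs, for all nonzero differences of points of $V$, and for all nonzero values of the $f_l$ on $V^k$. Assume that they do.

For $v\in V$ define
$$r(v)=\#\{v':\operatorname{Re}\ell_+(v')<\operatorname{Re}\ell_+(v)\},\qquad r'(v)=\#\{v':\operatorname{Re}\ell_+(v')>\operatorname{Re}\ell_+(v)\}.$$
Call $(r(v),r'(v))$ the *name* of $v$. It has polynomially many bits. Distinct points have distinct values of $r$, and the multiplicity of $v$ is $D-r(v)-r'(v)$.

We have $\operatorname{Re}\ell_-(y)=\operatorname{Re}\ell_+(\bar y)$, and $V$ is invariant under conjugation. So the two counts taken with $\ell_-$ are $r(\bar v)$ and $r'(\bar v)$. Moreover,
$$v\text{ is real}\iff r(v)=r(\bar v).\tag{8}$$

### Step 2: an oracle for the real solutions

Define a finite language $\mathcal O$. It contains the string
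$$z=\bigl((\rho_1,\rho_1'),\dots,(\rho_k,\rho_k'),\ \varepsilon\bigr),\qquad\varepsilon\in\{0,1\}^q,$$
exactly when the pairs are names of real points $v_1,\dots,v_k$ and $\varepsilon_l=\mathbf 1[f_l(v_1,\dots,v_k)>0]$ for every $l$.

**Claim.** For any polynomial $t$, there are summable integers $B_z$ and $N'\ne0$ such that $|B_z/N'-\mathbf 1[z\in\mathcal O]|\le2^{-t}$ for all $z$.

Let $W=\{\pm i\}\times V^k$, where the first factor is given by the monic equation $\iota^2=-1$. Write $\ell_\iota(y)=\sum_j(a_j+\iota b_j)y_j$. For $w=(\iota,v_1,\dots,v_k)$ and $v\in V$, consider the integer circuits
$$\ell_\iota(v_j-v),\quad\ell_\iota(v-v_j),\quad\ell_{-\iota}(v_j-v)\quad(j\le k),\qquad(a_0+\iota b_0)f_l(v_1,\dots,v_k)\quad(l\le q).$$
By Step 1, they satisfy (5) with $K=4mK_0$.

For $\iota=i$, the three counts belonging to $v_j$ are $r(v_j)$, $r'(v_j)$ and $r(\bar v_j)$. For $\iota=-i$, the roles of $v_j$ and $\bar v_j$ are exchanged. In both cases, by (8), the first and third counts agree exactly when $v_j$ is real. When all $v_j$ are real, the count belonging to $f_l$ is $D\cdot\mathbf 1[f_l>0]$.

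If $z$ is malformed, or some $\rho_j+\rho_j'\ge D$, then $z\notin\mathcal O$ and we set $B_z=0$. Otherwise let $c(z)$ consist of the triples $(\rho_j,\rho_j',\rho_j)$ and the numbers $D\varepsilon_l$. Then
$$h(c(z))=\mu(z)\cdot\mathbf 1[z\in\mathcal O],\qquad\text{where }\ \mu(z)=2\prod_j(D-\rho_j-\rho_j').$$

Apply Proposition 15 with error $2^{-t-1}$. Set $B_z=\lfloor2^b/\mu(z)\rfloor S_{c(z)}$ and $N'=2^bN$. The error is at most $2^{-t-1}+2D^k2^{-b}$, which is at most $2^{-t}$ for a polynomial $b$. This proves the claim.

### Step 3: removing the quantifiers

Replace each quantifier in (2) by a Boolean quantifier over names of real points. A pair $\nu$ names a real point exactly when $(\nu,\dots,\nu,\varepsilon)\in\mathcal O$ for some $\varepsilon$. The condition $\chi$ holds at the points named $\nu_1,\dots,\nu_k$ exactly when $(\nu_1,\dots,\nu_k,\varepsilon)\in\mathcal O$ for some $\varepsilon$ satisfying $\chi$.

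So (2) is decided by a fixed polynomial-time machine with boundedly many alternations and oracle $\mathcal O$.

Toda's proof [Tod] relativizes, and the machines it constructs do not depend on the oracle. Hence (2) can be decided in polynomial time, given the number of accepting paths of a fixed nondeterministic polynomial-time machine $\mathcal N^{\mathcal O}$ on inputs of our choice. It remains to compute such a number $g$.

We may assume that every path makes exactly $e$ queries, where $e$ is even. Let $\pi$ range over the accepting paths of $\mathcal N$ with guessed oracle answers. There are at most $2^d$ of these, with $d$ polynomial. If $\pi$ has queries $z_1,\dots,z_e$ and guessed answers $\alpha_1,\dots,\alpha_e$, then
$$g=\sum_\pi\prod_{j=1}^e\mathbf 1\bigl[\alpha_j\text{ is the correct answer to }z_j\bigr].$$
Define
$$X=\sum_\pi\prod_{j=1}^e\begin{cases}B_{z_j}&\text{if }\alpha_j=\text{yes},\\N'-B_{z_j}&\text{if }\alpha_j=\text{no},\end{cases}\qquad\qquad Y=(N')^e>0 .$$
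Both are summable, by the closure properties in Section 5. This is where the common denominator is needed.

We have $|X/Y-g|\le2^d\bigl((1+2^{-t})^e-1\bigr)$. Neither $d$ nor $e$ depends on $t$, so a polynomial $t$ makes this at most $1/4$.

For every short integer $g'$, the summable integer $2X-(2g'+1)Y$ is then nonzero, and it is positive exactly when $g>g'$. Lemma 13 and binary search determine $g$.

The algorithm runs in polynomial time with a $\mathsf C_2\mathsf P$ oracle. It errs only if Step 1 fails or one of polynomially many sign tests fails. The total probability of this is less than $1/3$. Finally, $\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf{PP}^{\mathsf C_2\mathsf P}=\mathsf C_3\mathsf P$. ∎

## 8. Quantiles with unknown probabilities

A *parametric cost chain* is a finite directed multigraph with an initial state $q_0$ and a target $q_*$. Each edge $e$ has a cost $\kappa(e)\in\mathbb N$, written in binary, and a real variable $x_e$ as its probability. The only edge leaving $q_*$ is a loop of cost $0$ and probability $1$. We assume the normal form of [HKL], in which every zero-cost edge leads to $q_*$.

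Let $\Pr_x(K\le b)$ be the probability of reaching $q_*$ with total cost at most $b$. It is a polynomial in $x$, whose degree may be exponential.

In Theorem 3, atoms are polynomial inequalities in the real variables and in such terms. The requirement that $x$ be stochastic can be written in the sentence. A typical sentence asks whether there are design parameters such that, for all perturbations in a given semialgebraic set, the budget $b$ is met with probability at least $\tau$.

**Proof of Theorem 3.** Let $\mathbf M(x,T)$ be the matrix whose $(q,q')$ entry is $\sum_ex_eT^{\kappa(e)}$, summed over the edges from $q$ to $q'$. A run that reaches $q_*$ with cost at most $b$ does so within $b+1$ steps. So, for $2^n>b$,
$$\Pr\nolimits_x(K\le b)=[T^b]\ \Bigl(\bigl(\mathbf M(x,T)^{b+1}\bigr)_{q_0,q_*}\prod_{i<n}(1+T^{2^i})\Bigr).$$
By repeated squaring, the right side has the form $[T^b]G(x,T)$ for a circuit $G$.

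Allow circuits to contain gates of this form. The proof of Theorem 1 uses only three properties of circuits.

1. *Short bounds on the degree and on the logarithm of the norm.* These persist, since extracting a coefficient increases neither quantity.
2. *Closure under arithmetic, substitution and partial derivatives.* This persists by the chain rule and the identity $\partial_i[T^b]G=[T^b]\partial_iG$.
3. *Polynomial-time evaluation modulo primes above a short threshold.* By (4), evaluation is now in $\mathsf{FP}^{\mathsf{PP}}$.

The same proof therefore applies with one additional PP oracle at the bottom. The terms of (7) are computable in $\mathsf{FP}^{\mathsf C_2\mathsf P}$, and Lemma 13 uses a $\mathsf C_3\mathsf P$ oracle. ∎
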